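\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\par\noindent{\it #1.}~~}{\hfill$\square$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}

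\title{Reachable sets, conservation laws, and exact finite-dimensional
reduction for quantum systems with discrete spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the closure of every reachable set of a closed quantum system whose
drift is bounded from below and has compact resolvent. The controls may be
arbitrary bounded perturbations of the drift. They may also be unbounded, if the
spectrum of the drift contains no infinite arithmetic progression. The system is
not assumed to be controllable. We prove that one state can be approximately
steered to another if and only if all polynomial conservation laws take the same
values on both, and we obtain the corresponding results for density matrices and
unitary gates. When a transfer is impossible, the conservation laws give the exact
value of the best attainable overlap.

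The proofs rest on a structure theorem: the closure of the set of propagators is
generated by a torus and by copies of $\mathrm{SU}(2)$ arranged along a possibly
infinite Dynkin diagram. We also deduce that, between states of bounded energy,
approximate reachability is equivalent to exact reachability for a
finite-dimensional quantum system.
\end{abstract}

\section{Introduction}

We are interested in closed quantum systems
\begin{equation}\label{eq-0}
i\dot\psi(t)=H(u(t))\psi(t),\qquad u(t)\in U,
\end{equation}
whose state lies in the unit sphere $\Sph$ of a separable complex Hilbert space
$\HH$. The main example is the bilinear Schr\"odinger equation, where
$H(u)=H_0+u_1H_1+\dots+u_mH_m$. The basic problem about \eqref{eq-0} is to decide
which states can be steered to which.

In finite dimension this problem has a classical answer. The closure of the set of
propagators is a compact Lie group (see \cite{JS}), and the orbits of a compact
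linear group are separated by its invariant polynomials. Controllability is the
case of a single orbit, characterized in \cite{AD}. Boscain, Gauthier, Rossi and
Sigalotti \cite{BGRS} showed that approximate and exact controllability are then
the same property. Criteria based on the symmetries of two copies of the system
were given in \cite{ZS,ZZSB}.

In infinite dimension, bounded control operators never give exact controllability
\cite{BMS}, and one studies the closure of the reachable sets. Many conditions are
known under which this closure is the whole sphere. They require non-resonant
transitions \cite{CMSB,BCCS,Ner,BLP}, rank conditions on Lie algebras
\cite{BCS,Keyl}, saturating families of potentials \cite{BP}, or, in \cite{BGRS},
a conical intersection between any two consecutive eigenvalues. These conditions
say nothing about a system for which they fail, as often happens in the presence
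of symmetries, degenerate levels or identical particles. To our knowledge, the
reachable sets of uncontrollable infinite-dimensional systems have been described
only for special models, such as the harmonic oscillator \cite{MR} or systems which
split into finite-dimensional blocks \cite{KZS}. The finite-dimensional argument is
not available, since the group of propagators is in general not even locally
compact and has no Haar measure.

In this paper we show that the finite-dimensional answer nevertheless survives. By
a \emph{polynomial conservation law} we mean a function
$$p_S(\psi)=\langle\psi^{\otimes l},S\psi^{\otimes k}\rangle,$$
where the bounded operator $S$ intertwines the evolution of $k$ copies of the
system with that of $l$ copies. For $k=l=1$ this is the mean value of a conserved
observable. For two particles which do not interact, the purity of the reduced
state of one of them is an example with $k=l=2$.

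Assume that the drift is bounded from below and has compact resolvent. Assume also
that either the controls are bounded operators, as in \cite{BGRS}, or the spectrum
of the drift contains no infinite arithmetic progression. (The precise hypotheses
are in Section~\ref{s-basic}.) Our main results are the following:
\begin{itemize}
\item $\psi$ can be approximately steered to $\phi$ if and only if
$p_S(\psi)=p_S(\phi)$ for every conservation law, and analogous statements hold for
density matrices and unitary gates (Theorem~\ref{t-main});
\item for any two states, the best overlap attainable by control equals the best
upper bound that a conservation law gives through the Cauchy--Schwarz inequality
(Theorem~\ref{t-overlap});
\item the closure of the set of propagators is the closure of an increasing union
of compact groups, described by a Dynkin diagram (Theorem~\ref{t-structure});
\item between states of bounded energy, approximate reachability is equivalent to
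exact reachability for a finite-dimensional system (Theorem~\ref{t-exact}).
\end{itemize}

Several tools come from earlier work. Selecting one transition frequency by
averaging over the free evolution is the basic mechanism of the Lie--Galerkin
method \cite{BCCS,BCS}; see also \cite{Keyl}. The fact that integrable roots force
a Lie algebra to be locally finite is due to Neeb \cite{Neeb}, and the resulting
algebras are classified in \cite{NS}. The norm used in Section~\ref{s-laws} is that
of the Fourier--Stieltjes algebra \cite{Eym}. Comparing norms on an orbit through
high tensor powers, with a polynomial loss, is an idea found in \cite{Bar}.

\medskip
The paper is organized as follows. In Section~\ref{s-laws} we state
Theorems~\ref{t-main} and \ref{t-overlap} and deduce them from the existence of
suitable finite-dimensional models. In Section~\ref{s-structure} we prove the
structure theorem and construct these models. Section~\ref{s-exact} is devoted to
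the equivalence between approximate and exact reachability. In
Section~\ref{s-appl} we give applications to the simulation of Hamiltonians and to
conical intersections.

\section{Conservation laws and reachable sets}\label{s-laws}

\subsection{Basic definitions and facts}\label{s-basic}

The control set $U$ is arbitrary, and no regularity of $u\mapsto H(u)$ is needed.
Scalar products are linear in the second variable. We make two assumptions.

\begin{itemize}
\item[{\bf (A)}] Each $H(u)$ is self-adjoint. For some $u_0\in U$ the operator
$H_0=H(u_0)$ is bounded from below and has compact resolvent. The space $\DD$ of
finite linear combinations of eigenvectors of $H_0$ is a core for every $H(u)$.
\item[{\bf (B)}] At least one of the following holds:
\begin{itemize}
\item[{\bf (B1)}] $H(u)-H_0$ is bounded for every $u\in U$;
\item[{\bf (B2)}] the spectrum of $H_0$ contains no set $\{a+nb\mid n\in\N\}$ with
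$b>0$.
\end{itemize}
\end{itemize}

All the systems considered in \cite{BGRS} satisfy {\bf (A)} and {\bf (B1)}, for
any choice of $u_0$. We write $\HH_{\le E}$ for the finite-dimensional space
spanned by the eigenvectors of $H_0$ with eigenvalue at most $E$.

\begin{definition}
A {\em propagator} is a finite product of operators $e^{-itH(u)}$ with $t\ge0$ and
$u\in U$. The {\em dynamical group} $G$ is the closure of the set of propagators in
the unitary group $\Un(\HH)$, for the strong topology. A state $\phi$ is
{\em approximately reachable} from $\psi$ if it lies in the closure of $G\psi$.
\end{definition}

We check in Section~\ref{s-tangent} that $G$ is a group. For a bilinear system with
bounded $H_1,\dots,H_m$, one gets the same $G$ with $L^\infty$ controls, since the
propagator depends continuously on the control in $L^1$.

\begin{definition}
A {\em conservation law} of type $(k,l)$, with $k,l\ge0$, is a bounded operator
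$S:\HH^{\otimes k}\to\HH^{\otimes l}$ such that
$$S\,(e^{-itH(u)})^{\otimes k}=(e^{-itH(u)})^{\otimes l}\,S
\qquad\mbox{for all }t\in\R,\ u\in U.$$
Here $\HH^{\otimes0}=\C$. We set
$p_S(\psi)=\langle\psi^{\otimes l},S\psi^{\otimes k}\rangle$ and denote by $\CC_k$
the von Neumann algebra of conservation laws of type $(k,k)$.
\end{definition}

By continuity, $Sg^{\otimes k}=g^{\otimes l}S$ for every $g\in G$. By the
bicommutant theorem, the commutant of $\CC_k$ is
$$\Al_k=\mbox{weak closure of }\spn\{g^{\otimes k}\mid g\in G\}.$$

For an operator $X$ we write
$X^{(k)}=\sum_j1\otimes\dots\otimes X\otimes\dots\otimes1$, with $X$ in the $j$th of
$k$ factors. A conservation law preserves the total energy. It is therefore a
sequence of finite matrices, subject to the linear equations
$SH(u)^{(k)}=H(u)^{(l)}S$.

\subsection{Conservation laws determine the reachable sets}

The main result of the paper is the following.

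\begin{theorem}\label{t-main}
Assume {\bf (A)} and {\bf (B)}.
\begin{itemize}
\item[(i)] Let $\psi,\phi\in\Sph$. Then $\phi$ is approximately reachable from
$\psi$ if and only if $p_S(\psi)=p_S(\phi)$ for every conservation law $S$. It is
approximately reachable up to a global phase if and only if this holds for all
$S\in\CC_k$, $k\ge1$.
\item[(ii)] Let $\rho,\sigma$ be density matrices. Then $\sigma$ is in the
trace-norm closure of $\{g\rho g^*\mid g\in G\}$ if and only if
$\tr(S\rho^{\otimes k})=\tr(S\sigma^{\otimes k})$ for all $S\in\CC_k$, $k\ge1$.
\item[(iii)] A unitary operator $\Upsilon$ belongs to $G$ if and only if
$S\Upsilon^{\otimes k}=\Upsilon^{\otimes l}S$ for all $k,l$ and every conservation
law $S$ of type $(k,l)$.
\end{itemize}
\end{theorem}

The theorem has a quantitative form. If $S\in\CC_k$ is positive and invertible and
$g\in G$, then
$$|\langle\phi,g\psi\rangle|^{2k}
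=|\langle S^{-1/2}\phi^{\otimes k},g^{\otimes k}S^{1/2}\psi^{\otimes k}\rangle|^2
\le p_S(\psi)\,p_{S^{-1}}(\phi).$$
These elementary bounds turn out to be the only limitation.

\begin{theorem}\label{t-overlap}
Assume {\bf (A)} and {\bf (B)}. For all $\psi,\phi\in\Sph$,
$$\sup_{g\in G}|\langle\phi,g\psi\rangle|
=\inf\Big\{\big(p_S(\psi)\,p_{S^{-1}}(\phi)\big)^{\frac1{2k}}\ \Big|\
k\ge1,\ S\in\CC_k\mbox{ positive and invertible}\Big\}.$$
\end{theorem}

Both theorems rely on the next proposition, which is proved in
Section~\ref{s-structure}.

\begin{proposition}\label{p-model}
Assume {\bf (A)} and {\bf (B)}. For every $E\in\R$ there exist a
finite-dimensional space $F$, invariant under $\CC_1$ and with
$\HH_{\le E}\subset F\subset\DD$, and a compact connected group $K\subset\Un(F)$
with the following properties, where $P$ is the orthogonal projection onto $F$:
\begin{itemize}
\item[(a)] each $\kappa\in K$ is a limit of restrictions of elements of $G$ which
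preserve $F$;
\item[(b)] $(PgP)^{\otimes k}\in\spn\{\kappa^{\otimes k}\mid\kappa\in K\}$ for all
$g\in G$ and $k\ge1$.
\end{itemize}
\end{proposition}

Truncating two states destroys the equality of their conservation laws, so the
proposition cannot be applied to them directly. We use instead a quantity which is
stable under truncation. Let $\omega(X)=\tr(\tau X)$, with $\tau$ of trace class,
and set
$$\|\omega\|_k=\sup\{|\omega^{\otimes k}(a)|\mid a\in\Al_k,\ \|a\|\le1\},
\qquad\|\omega\|_0=1.$$

\begin{lemma}\label{l-radius}
Assume {\bf (A)} and {\bf (B)}. Then
$$\sup_{g\in G}|\omega(g)|=\lim_{k\to\infty}\|\omega\|_k^{1/k}
=\inf_{k\ge1}\|\omega\|_k^{1/k}.$$
If $\tau=P\tau P$, with $P$ and $K$ as in Proposition~\ref{p-model}, this number
equals $\max_{\kappa\in K}|\tr(\tau\kappa)|$.
\end{lemma}

\begin{proof}
Let $M=\sup_G|\omega|$. Taking $a=g^{\otimes k}$ gives $\|\omega\|_k\ge M^k$.

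Assume first that $\tau=P\tau P$. Set $d=\dim F$ and
$M_K=\max_K|\tr(\tau\kappa)|$. By (a), $M_K\le M$. The $*$-algebra
$\spn\{\kappa^{\otimes k}\}$ is isomorphic to $\bigoplus_\pi\mathrm{End}(V_\pi)$,
where $\pi$ runs over the inequivalent irreducible representations of $K$ occurring
in $F^{\otimes k}$. It is contained in the $k$th symmetric power of
$\mathrm{End}(F)$, so that $\sum_\pi(\dim V_\pi)^2\le(k+1)^{d^2}$.

Let $a\in\Al_k$ with $\|a\|\le1$. By (b), the operator
$b=P^{\otimes k}aP^{\otimes k}$ belongs to this algebra. Its components $b_\pi$
have norm at most one. Schur's orthogonality relations give
$$b=\int_K\beta(\kappa)\kappa^{\otimes k}\,d\kappa,\qquad
\beta(\kappa)=\sum_\pi\dim V_\pi\ \tr\big(b_\pi\pi(\kappa)^*\big),$$
and $|\beta|\le(k+1)^{d^2}$. Since $\omega^{\otimes k}(a)=\omega^{\otimes k}(b)$,
we obtain
\begin{equation}\label{eq-PW}
\|\omega\|_k\le(k+1)^{d^2}M_K^k\le(k+1)^{d^2}M^k.
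\end{equation}
This proves the lemma in this case.

For a general $\tau$, fix $\eps>0$ and take $E$ so large that $\tau-P\tau P$ has
trace norm at most $\eps$. Write $\omega=\omega'+\omega''$, where $\omega'$
corresponds to $P\tau P$. Then $\sup_G|\omega'|\le M+\eps$. By Kaplansky's density
theorem, $\|\omega\|_k$ can be computed on finite sums
$a=\sum_sc_sg_s^{\otimes k}$ with $g_s\in G$ and $\|a\|\le1$. For such a sum,
$$\omega^{\otimes k}(a)=\sum_sc_s\big(\omega'(g_s)+\omega''(g_s)\big)^k
=\sum_{j=0}^k\binom kj\,\omega'^{\otimes j}(a_j),$$
where
$$a_j=\sum_sc_s\,\omega''(g_s)^{k-j}g_s^{\otimes j}
=\big(\mathrm{id}\otimes\omega''^{\otimes(k-j)}\big)(a).$$
The first expression shows that $a_j\in\Al_j$, and the second that
$\|a_j\|\le\eps^{k-j}$. Applying \eqref{eq-PW} to $\omega'$, we get
$$\|\omega\|_k\le\sum_{j=0}^k\binom kj\|\omega'\|_j\,\eps^{k-j}
\le(k+1)^{d^2}(M+2\eps)^k.$$
We conclude by taking $k$th roots and letting first $k\to\infty$, then
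$\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-overlap}]
A theorem of Alberti \cite{Alb} states that, for a von Neumann algebra
$\mathcal M$ with commutant $\mathcal M'$ and two unit vectors $\xi,\eta$,
$$\sup_{a\in\mathcal M',\,\|a\|\le1}|\langle\eta,a\xi\rangle|^2
=\inf_S\,\langle\xi,S\xi\rangle\langle\eta,S^{-1}\eta\rangle,$$
where $S$ runs over the positive invertible elements of $\mathcal M$. Apply it with
$\mathcal M=\CC_k$, $\xi=\psi^{\otimes k}$ and $\eta=\phi^{\otimes k}$. The
left-hand side is $\|\omega\|_k^2$ for $\omega(X)=\langle\phi,X\psi\rangle$, and
Lemma~\ref{l-radius} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
In each statement the condition is necessary by continuity. We prove that it is
sufficient.

(i) Assume that $p_S(\psi)=p_S(\phi)$ for all $S\in\CC_k$, $k\ge1$. Applied to
$S^*S$, this shows that $S\psi^{\otimes k}\mapsto S\phi^{\otimes k}$ is a
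well-defined isometry on $\CC_k\psi^{\otimes k}$. Extend it by continuity, and by
zero on the orthogonal complement. The resulting contraction $a$ commutes with
$\CC_k$, so $a\in\Al_k$, and $a\psi^{\otimes k}=\phi^{\otimes k}$. Hence
$\|\omega\|_k=1$ for $\omega(X)=\langle\phi,X\psi\rangle$ and all $k$. By
Lemma~\ref{l-radius}, $\sup_G|\langle\phi,g\psi\rangle|=1$. This is the statement
up to a phase.

To fix the phase, consider the system $H(u)\oplus0$ on $\HH\oplus\C$, which
satisfies {\bf (A)} and {\bf (B)}. The space $(\HH\oplus\C)^{\otimes k}$ is a
finite direct sum of tensor powers of $\HH$, so the conservation laws of the new
system are matrices of conservation laws of \eqref{eq-0}. They therefore agree on
$(\psi\oplus1)/\sqrt2$ and $(\phi\oplus1)/\sqrt2$. We get $g_n\in G$ and phases
$z_n$ with $z_n(g_n\psi\oplus1)\to\phi\oplus1$. Thus $z_n\to1$ and
$g_n\psi\to\phi$.

(ii) Let $N$ be a diagonal operator on $\ell^2(\N)$ whose eigenvalues tend to
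$+\infty$ and are linearly independent over $\Q$ modulo the rational span of the
spectrum of $H_0$. Consider on $\HH\otimes\ell^2$ the Hamiltonians
$$H(u)\otimes1+1\otimes(N+B),\qquad u\in U,\quad B\mbox{ bounded and self-adjoint}.$$
They satisfy {\bf (A)}, with drift $H_0\otimes1+1\otimes N$. They also satisfy
{\bf (B)}, because the terms of an arithmetic progression in the spectrum of this
drift must all involve the same eigenvalue of $N$. By Lemma~\ref{l-tangent} below,
the dynamical group contains every $1\otimes e^{-iB}$. Hence it contains every
$g\otimes v$ with $g\in G$ and $v\in\Un(\ell^2)$.

The commutant of $\{v^{\otimes k}\}$ is spanned by the permutations $\pi$ of the
factors (Schur--Weyl duality). So the conservation laws of type $(k,k)$ of the new
system are the sums $\sum_\pi S_\pi\otimes\pi$ with $S_\pi\in\CC_k$. Let
$\Psi,\Phi\in\HH\otimes\ell^2$ be unit vectors with partial traces $\rho,\sigma$.
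Since $\Psi^{\otimes k}$ is fixed by $\pi\otimes\pi$,
$$\langle\Psi^{\otimes k},(S\otimes\pi)\Psi^{\otimes k}\rangle
=\tr(S\pi^{-1}\rho^{\otimes k}),$$
and similarly for $\Phi$. As $S\pi^{-1}\in\CC_k$, all these laws agree on $\Psi$
and $\Phi$. By (i), $\Phi$ is a limit of vectors $(g\otimes v)\Psi$. Taking partial
traces gives the claim.

(iii) Given $\psi_1,\dots,\psi_r\in\Sph$, apply (i) to the direct sum of $r$ copies
of the system and to the states $r^{-1/2}(\psi_j)_j$ and
$r^{-1/2}(\Upsilon\psi_j)_j$. The conservation laws of the direct sum are matrices
of conservation laws of \eqref{eq-0}, so they agree on these two states. Hence
$\Upsilon$ is a strong limit of elements of $G$.
\end{proof}

\begin{remark}
No bound on $k$ is possible in Theorem~\ref{t-main}. Take two non-interacting
particles, each of which is fully controllable, so that $G$ consists of the
operators $g_1\otimes g_2$ on $\ell^2\otimes\ell^2$. For $S\in\CC_k$, the function
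$p_S$ is a polynomial in $\tr\rho,\dots,\tr\rho^k$, where $\rho$ is the reduced
state of the first particle. These numbers do not determine the spectrum of $\rho$,
which is conserved.
\end{remark}

\begin{remark}
Discreteness of the spectrum cannot be dropped. For a free particle on $\R$ with no
control, $\psi$ and $e^{-iH_0}\psi$ have the same conservation laws, but the first
state is not approximately reachable from the second. We do not know whether
{\bf (B)} can be dropped. It excludes, for instance, the harmonic oscillator in a
uniform field, whose dynamical group is not of the kind described in the next
section.
\end{remark}

\section{Structure of the dynamical group}\label{s-structure}

An operator on $\DD$ is called \emph{locally finite} if $\DD$ is a sum of
finite-dimensional invariant subspaces. A symmetric locally finite operator is
essentially self-adjoint, and its unitary group preserves $\DD$. For operators on
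$\DD$, the star denotes the formal adjoint.

\begin{theorem}\label{t-structure}
Assume {\bf (A)} and {\bf (B)}. There exist a compact connected abelian group
$T\subset G$, containing all $e^{-itH_0}$, and a finite or countable family of
operators $e_i:\DD\to\DD$, with $f_i=e_i^*$ and $h_i=[e_i,f_i]$, such that:
\begin{itemize}
\item[(a)] each $e_i$ is an eigenvector for conjugation by $T$, and
$$[h_i,h_j]=0,\qquad[h_i,e_j]=a_{ij}e_j,\qquad[e_i,f_j]=0\ \ (i\ne j),$$
where every finite principal submatrix of $(a_{ij})$ is the Cartan matrix of a
finite-dimensional semisimple Lie algebra;
\item[(b)] $e_i-f_i$ and $i(e_i+f_i)$ generate a homomorphic image $G_i$ of
$\mathrm{SU}(2)$, the group generated by $T$ and finitely many $G_i$ has compact
closure, and the group generated by $T$ and all the $G_i$ is a dense subgroup of
$G$;
\item[(c)] $\HH$ is an orthogonal sum of irreducible closed $G$-invariant
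subspaces, each generated by a vector annihilated by all the $f_i$.
\end{itemize}
\end{theorem}

By (a), each connected component of the Dynkin diagram of $(a_{ij})$ is either of
finite type or one of the five infinite diagrams
$A_\infty,A_{+\infty},B_\infty,C_\infty,D_\infty$ of \cite[Exercise~4.14]{Kac}.

\subsection{Some facts from Lie theory}

The first fact follows from the description of the irreducible
$\mathfrak{sl}_2$-modules, applied to each factor.

\begin{lemma}\label{l-sl2}
Let $[h,e]=2e$, $[h,f]=-2f$ and $[e,f]=h$. Let $y\ne0$ be an element of a direct
product of finite-dimensional modules, with $hy=ny$. If $efy=0$, then $fy=0$, the
number $n$ is a nonpositive integer, and $e^{1-n}y=0$.
\end{lemma}

A \emph{generalized Cartan matrix} is a finite square integer matrix $A=(a_{ij})$
with $a_{ii}=2$, $a_{ij}\le0$ for $i\ne j$, and $a_{ij}=0$ if and only if
$a_{ji}=0$. Let $\tilde{\mathfrak g}(A)$ be the Lie algebra defined from $A$ by the
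Chevalley relations, and let $\tilde{\mathfrak n}_+$ be its subalgebra generated by
the elements $\tilde e_i$, which is free. The Kac--Moody algebra $\mathfrak g(A)$
is the quotient of $\tilde{\mathfrak g}(A)$ by the largest ideal meeting the Cartan
subalgebra trivially \cite[Chapter~1]{Kac}.

\begin{theorem}[\cite{Kac}, Proposition 5.5 and Theorem 5.6]\label{t-kac}
If $A$ is not of finite type, then $\mathfrak g(A)$ has a positive root $\beta$
such that $2\beta$ is also a root.
\end{theorem}

We also use Serre's theorem: if $A$ is of finite type, the Chevalley relations
together with
$(\mathrm{ad}\,e_i)^{1-a_{ij}}e_j=(\mathrm{ad}\,f_i)^{1-a_{ij}}f_j=0$, $i\ne j$,
define a finite-dimensional semisimple Lie algebra.

\subsection{Tangent operators}\label{s-tangent}

Endow the linear maps $\DD\to\HH$ with the topology of pointwise convergence. This
is a Fr\'echet space, since $\DD$ has countable dimension. Let $\Gamma$ be a closed
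subsemigroup of $\Un(\HH)$ containing $e^{-isH_0}$ for all $s\ge0$. We define
$\TT(\Gamma)$ as the closure of the set of maps $A$ for which there is a curve
$g(\cdot)$ in $\Gamma$ with
$$\lim_{s\to0^+}\frac{g(s)v-v}{s}=-iAv\qquad\mbox{for all }v\in\DD.$$
Its elements are symmetric. We set $\TT_\C(\Gamma)=\TT(\Gamma)+i\TT(\Gamma)$.

\begin{lemma}\label{l-tangent}
\mbox{}
\begin{itemize}
\item[(a)] $\TT(\Gamma)$ is a real vector space. It is invariant under conjugation
by every $w$ such that $w^{\pm1}\in\Gamma$ and $w\DD=\DD$.
\item[(b)] If $A\in\TT(\Gamma)$ is essentially self-adjoint, then
$e^{-isA}\in\Gamma$ for all $s\in\R$.
\item[(c)] If $A\in\TT(\Gamma)$ is locally finite and $Y\in\TT_\C(\Gamma)$ maps
$\DD$ into itself, then $[A,Y]\in\TT_\C(\Gamma)$.
\end{itemize}
\end{lemma}

\begin{proof}
By multiplying, reparametrizing and conjugating curves, we see that $\TT(\Gamma)$
is a closed convex cone with the stated invariance. For $A\in\TT(\Gamma)$, a
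diagonal argument gives $g_n\in\Gamma$ and $s_n\to0^+$ such that
$(g_n-1)/s_n\to-iA$ on $\DD$. If $A$ is essentially self-adjoint, Trotter's
approximation theorem \cite[Chapter~1, Theorem~6.5]{EK} shows that
$g_n^{\lfloor s/s_n\rfloor}\to e^{-isA}$ strongly. This proves (b) for $s\ge0$.

If a self-adjoint operator $A$ has a basis of eigenvectors, the closure of
$\{e^{-isA}\mid s\ge0\}$ is a compact subsemigroup of $\Un(\HH)$, hence a group.
Let $T_0\subset\Gamma$ be this group for $H_0$. For $A\in\TT(\Gamma)$ and a
continuous function $q:T_0\to\R$, set
$$A_q=\int_{T_0}q(\theta)\,\theta A\theta^{-1}\,d\theta.$$
Then $A_q\in\TT(\Gamma)$ whenever $q\ge0$. The average $A_1$ preserves each
eigenspace of $H_0$, so it has a basis of eigenvectors in $\DD$. Therefore
$e^{-isA_1}\in\Gamma$ for all real $s$, and $-A_1\in\TT(\Gamma)$. Taking a large
constant $c$, we get $A_q=A_{q+c}-cA_1\in\TT(\Gamma)$ for every $q$. Letting $-q$
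run over an approximate identity, we obtain $-A\in\TT(\Gamma)$. This proves (a) and
(b).

For (c), differentiate $e^{-isA}Ye^{isA}\in\TT_\C(\Gamma)$ at $s=0$. On a given
vector of $\DD$ the computation takes place in a finite-dimensional space.
\end{proof}

Each $H(u)$ belongs to $\TT(G)$ and is essentially self-adjoint on $\DD$. By (b),
$G$ contains the inverses of all propagators. Hence $G$ is a group.

\subsection{Root decomposition}\label{s-roots}

Fix one of the alternatives {\bf (B1)}, {\bf (B2)} that holds. For $\nu\in\R$, let
$L^\nu$ be the set of $X\in\TT_\C(G)$ which map each eigenspace $\ker(H_0-E)$ into
$\ker(H_0-E-\nu)$. \emph{In case} {\bf (B1)} \emph{we require in addition that $X$
be bounded.} Set $L=\bigoplus_\nu L^\nu$, and notice that $(L^\nu)^*=L^{-\nu}$.

The space $L$ is a Lie algebra. In case {\bf (B1)}, the symmetric elements of $L$
generate norm-continuous subgroups of $G$, and it suffices to differentiate their
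group commutators. In case {\bf (B2)}, the spectrum of $H_0$ splits, for each
$\nu\ne0$, into finite maximal progressions of step $|\nu|$. So $X+X^*$ and
$i(X-X^*)$ are locally finite for every $X\in L^\nu$, also for $\nu=0$, and
Lemma~\ref{l-tangent}(c) applies.

Choose a maximal family $\hh$ of commuting symmetric elements of $L^0$. It is a
real vector space. The space $\DD$ is the orthogonal direct sum of the joint
eigenspaces $\HH_\lambda$ of $H_0$ and $\hh$, which are finite-dimensional. We call
the joint eigenvalue $\lambda\in\R\times\hh^*$ a \emph{weight}, and its first
component its \emph{energy}. Order $\R\times\hh^*$ lexicographically, using any
total order on $\hh^*$ compatible with addition. Only finitely many weights have
energy below a given number, so the set of weights is well ordered.

Let $T\subset G$ be the closure of $\{e^{i(sH_0+h)}\mid s\in\R,\ h\in\hh\}$. It is
a compact connected abelian group. Its characters are the functions $\chi_\alpha$
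determined by the integer combinations $\alpha$ of weights. For $X\in\TT_\C(G)$,
the operator
$$X_\alpha=\int_T\overline{\chi_\alpha(\theta)}\,\theta X\theta^{-1}\,d\theta$$
belongs to $\TT_\C(G)$, maps each $\HH_\lambda$ into $\HH_{\lambda+\alpha}$, and is
bounded if $X$ is. Set
$$L_\alpha=\{X\in L\mid X\HH_\lambda\subset\HH_{\lambda+\alpha}
\mbox{ for all }\lambda\}.$$
Then $[L_\alpha,L_\beta]\subset L_{\alpha+\beta}$ and $L_\alpha^*=L_{-\alpha}$. By
maximality, $L_0=\hh+i\hh$. In both cases
\begin{equation}\label{eq-comp}
(H(u)-H_0)_\alpha\in L_\alpha\qquad\mbox{for all $u$ and $\alpha$}.
\end{equation}
We say that $\alpha\ne0$ is a \emph{root} if $L_\alpha\ne0$.

\begin{lemma}\label{l-root}
Let $\alpha>0$ be a root. Then $L_\alpha=\C e$, where $e$, $f=e^*$ and $h=[e,f]$
satisfy the relations of $\mathfrak{sl}_2$, and $\DD$ is a direct sum of
finite-dimensional modules for them. Moreover, $2\alpha$ is not a root.
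\end{lemma}

\begin{proof}
Take $e\in L_\alpha\setminus\{0\}$. Then $h=[e,e^*]\in\hh$ and
$[h,e]=\alpha(h)e$. If $v$ is a weight vector with $fv=0$ and $hv=-av$, then
$fe^{n+1}v=\sum_{j=0}^n(a-j\alpha(h))e^nv$. Hence
\begin{equation}\label{eq-string}
\|e^{n+1}v\|^2=(n+1)\Big(a-\frac n2\alpha(h)\Big)\|e^nv\|^2,\qquad n\ge0.
\end{equation}
Let $\lambda$ be the least weight with $e\HH_\lambda\ne0$, and take
$v\in\HH_\lambda$ with $ev\ne0$. By minimality $efv=0$. So $fv=0$, and $a>0$.

Suppose that $\alpha(h)\le0$. Then \eqref{eq-string} shows that $e$ is unbounded,
which is excluded in case {\bf (B1)}. It also shows that all the $\lambda+n\alpha$
are weights. They cannot have the same energy, so their energies form an infinite
arithmetic progression, which is excluded in case {\bf (B2)}. Thus $\alpha(h)>0$,
and we rescale $e$ so that $\alpha(h)=2$.

Now \eqref{eq-string} implies that every weight vector in $\ker f$ is annihilated
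by a power of $e$, and so generates a finite-dimensional module. Since
$\HH_\lambda=(\HH_\lambda\cap\ker f)\oplus e\HH_{\lambda-\alpha}$, induction on
$\lambda$ shows that these modules span $\DD$. Hence $\DD=\bigoplus_rM_r$, where
the $M_r$ are finite-dimensional modules.

It follows that $L$, with the adjoint action, embeds in
$\prod_{r,s}\mathrm{Hom}(M_r,M_s)$. By Lemma~\ref{l-sl2}, the map
$Y\mapsto[e,[f,Y]]$ is injective on $L_\alpha$ and on $L_{2\alpha}$. It sends
$L_\alpha$ into $[e,L_0]=\C e$, so $L_\alpha=\C e$. It then sends $L_{2\alpha}$
into $[e,L_\alpha]=0$, so $L_{2\alpha}=0$.
\end{proof}

A positive root $\alpha$ is called \emph{simple} if $[L_\beta,L_\gamma]=0$ whenever
$\beta,\gamma>0$ and $\beta+\gamma=\alpha$. Let $(\alpha_i)$ be the simple roots,
let $e_i,f_i,h_i$ be the corresponding triples, and set $a_{ij}=\alpha_j(h_i)$. We
also set
$$R_E=\{\alpha>0\mid L_{-\alpha}\HH_{\le E}\ne0\}.$$
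The space $\HH_{\le E}$ is invariant under $L_{-\beta}$ for every $\beta>0$. The
set $R_E$ is finite, since it consists of differences of weights of $\HH_{\le E}$.

\begin{lemma}\label{l-simple}
The $e_i$ generate the Lie algebra $\bigoplus_{\alpha>0}L_\alpha$, and
$[e_i,f_j]=0$ for $i\ne j$. For every finite set $I$ of indices, the matrix
$A=(a_{ij})_{i,j\in I}$ is a Cartan matrix of finite type, and the operators
$e_i$, $i\in I$, generate a finite-dimensional Lie algebra.
\end{lemma}

\begin{proof}
Every positive root lies in some $R_E$. If $\alpha\in R_E$ is not simple, then
$L_\alpha=[L_\beta,L_\gamma]$ with $0<\beta,\gamma<\alpha$. Both $\beta$ and
$\gamma$ lie in $R_E$, for otherwise $[L_{-\beta},L_{-\gamma}]$ would vanish on
$\HH_{\le E}$. Induction on the finite set $R_E$ proves the first claim.

Let $\alpha_i>\alpha_j$. Since $\alpha_i$ is simple and
$[f_j,e_i]\in L_{\alpha_i-\alpha_j}$, we have $[e_j,[f_j,e_i]]=0$. By
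Lemma~\ref{l-sl2}, $[f_j,e_i]=0$, and taking adjoints gives $[f_i,e_j]=0$.
Lemma~\ref{l-sl2} then shows, for all $i\ne j$, that $a_{ij}$ is a nonpositive
integer and that $(\mathrm{ad}\,e_i)^{1-a_{ij}}e_j=0$. If $a_{ij}=0$, then $e_i$
commutes with $e_j$ and $f_j$, so $a_{ji}=0$. Thus $A$ is a generalized Cartan
matrix.

Consider the homomorphism $\tilde{\mathfrak n}_+\to L$ sending $\tilde e_i$ to
$e_i$, and let $\mathfrak r$ be the span of the multihomogeneous elements of its
kernel. This space is stable under the Cartan subalgebra of
$\tilde{\mathfrak g}(A)$ and under each $\mathrm{ad}\,\tilde e_i$. It is also
stable under each $\mathrm{ad}\,\tilde f_i$, because the $e_i,f_i,h_i$ satisfy the
Chevalley relations and $\mathfrak r$ contains no $\tilde e_i$. So $\mathfrak r$ is
an ideal meeting the Cartan subalgebra trivially, and it vanishes in
$\mathfrak g(A)$. Consequently, if $(n_i)_{i\in I}$ are the coordinates of a
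positive root of $\mathfrak g(A)$, then $\sum n_i\alpha_i$ is a positive root of
$L$.

Twice a root of $L$ is never a root. By Theorem~\ref{t-kac}, $A$ is of finite type,
and Serre's theorem concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t-structure} and of Proposition~\ref{p-model}}

For a finite set $I$ of indices, let $F_{E,I}$ be the smallest subspace containing
$\HH_{\le E}$ and invariant under the $e_i$, $i\in I$. These operators generate a
finite-dimensional Lie algebra. It has a basis of root vectors, which are locally
nilpotent on $\DD$ by Lemma~\ref{l-root}. By the Poincar\'e--Birkhoff--Witt
theorem, $F_{E,I}$ is finite-dimensional. It is spanned by weight vectors. The
relations $[e_i,f_j]=\delta_{ij}h_i$ show that it is invariant under all the $f_j$.

\medskip
\begin{proof}[Proof of Theorem~\ref{t-structure}]
Statement (a) follows from Lemma~\ref{l-simple}. By Lemma~\ref{l-root}, each triple
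$e_i,f_i,h_i$ integrates to a unitary representation of $\mathrm{SU}(2)$ which
preserves $\DD$. Its image $G_i$ lies in $G$ by Lemma~\ref{l-tangent}(b). The group
generated by $T$ and the $G_i$, $i\in I$, preserves the finite-dimensional spaces
$F_{E,I}$, whose union over $E$ is $\DD$. So its closure is compact.

Let $\Gamma$ be the closed group generated by $T$ and all the $G_i$. Then
$\TT_\C(\Gamma)$ contains $H_0$, $\hh$ and all the $e_i,f_i$. By
Lemmas~\ref{l-tangent}(c) and \ref{l-simple}, it contains every $L_\alpha$. Let
$(q_n)$ be an approximate identity on $T$ made of nonnegative trigonometric
polynomials. By \eqref{eq-comp}, the symmetric operators
$$\int_Tq_n(\theta)\,\theta(H(u)-H_0)\theta^{-1}\,d\theta$$
are finite sums of elements of the spaces $L_\alpha$. They converge to $H(u)-H_0$
on $\DD$. Hence $H(u)\in\TT(\Gamma)$, and Lemma~\ref{l-tangent}(b) gives
$\Gamma=G$. This proves (b).

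A nonzero closed invariant subspace contains a weight vector $v$ of least weight,
and $f_iv=0$ for all $i$. The closed span of the vectors $e_{i_1}\cdots e_{i_r}v$,
$r\ge0$, is invariant under $T$ and the $G_i$, hence under $G$. It is generated by
$v$, and its lowest weight space is $\C v$. A projection in this space which
commutes with $G$ either fixes or annihilates $v$, so the space is irreducible.
Zorn's lemma gives (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-model}]
Let $I=\{i\mid\alpha_i\in R_E\}$ and $F=F_{E,I}$. An element of $\CC_1$ preserves
$\HH_{\le E}$ and commutes with the $e_i$, so it preserves $F$. Let $K$ be the
closure of the group generated by the restrictions to $F$ of $T$ and of the $G_i$,
$i\in I$. It is compact and connected, and (a) holds.

If $j\notin I$, then $f_j$ annihilates $\HH_{\le E}$ and commutes with the $e_i$,
$i\in I$. Hence
\begin{equation}\label{eq-kill}
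f_jF=0\qquad\mbox{for }j\notin I.
\end{equation}

By Theorem~\ref{t-structure}(b), it suffices to prove (b) when $g$ lies in the
group generated by $T$ and the $G_j$, $j\in J$, for some finite $J\supset I$. On
the finite-dimensional space $F_{E,J}^{\otimes k}$, the operator $g^{\otimes k}$ is
a noncommutative polynomial in the $e_j^{(k)}$, the $f_j^{(k)}$ and the
$\theta^{\otimes k}$, $\theta\in T$. Using the commutation relations, we write it
as a linear combination of monomials
$$e_{i_1}^{(k)}\cdots e_{i_r}^{(k)}\,D\,f_{j_1}^{(k)}\cdots f_{j_s}^{(k)},$$
where $D$ is a product of operators $\theta^{\otimes k}$ and $h_j^{(k)}$. The
matrix element of such a monomial between $\xi,\eta\in F^{\otimes k}$ is
$$\big\langle f_{i_r}^{(k)}\cdots f_{i_1}^{(k)}\eta,\
D\,f_{j_1}^{(k)}\cdots f_{j_s}^{(k)}\xi\big\rangle.$$
All the $f_j^{(k)}$ preserve $F^{\otimes k}$. By \eqref{eq-kill}, the matrix
element vanishes unless all the indices $i_1,\dots,i_r,j_1,\dots,j_s$ lie in $I$.
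In that case every factor of the monomial preserves $F^{\otimes k}$. Its
restriction is either some $\kappa^{\otimes k}$ or a linear combination of
derivatives of curves of such operators. It therefore belongs to the
finite-dimensional algebra $\spn\{\kappa^{\otimes k}\mid\kappa\in K\}$.
\end{proof}

\section{Equivalence between approximate and exact reachability for states of
bounded energy}\label{s-exact}

The equivalence between approximate and exact controllability in \cite{BGRS} comes
from the compactness of a group of propagators. The next theorem is a counterpart
of this fact in infinite dimension, valid for each orbit. It also shows that
nothing is gained by leaving a suitable finite-dimensional space.

\begin{theorem}\label{t-exact}
Assume {\bf (A)} and {\bf (B)}. For every $E$ there exist a finite-dimensional
space $F\supset\HH_{\le E}$, with orthogonal projection $P$, and a compact
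connected group $K\subset\Un(F)$ such that:
\begin{itemize}
\item[(a)] every element of $K$ is a limit of restrictions to $F$ of propagators;
\item[(b)] for every $g\in G$, the operator $PgP$ is a convex combination of
elements of $K$.
\end{itemize}
Consequently, for all unit vectors $\psi,\phi\in F$,
$$\inf_{g\in G}\|g\psi-\phi\|=\min_{\kappa\in K}\|\kappa\psi-\phi\|.$$
In particular, $\phi$ is approximately reachable from $\psi$ for \eqref{eq-0} if
and only if it is exactly reachable for the finite-dimensional system
$\dot\psi=Y(t)\psi$, where $Y(t)$ takes values in the Lie algebra of $K$.
\end{theorem}

\begin{proof}
We may assume that $E\ge0$. Apply Proposition~\ref{p-model} to the system
$H(u)\oplus0$ on $\HH\oplus\C$. The space and the group it provides have the form
$F\oplus\C$ and $K\oplus1$, and (a) holds. For $\tau\in\mathrm{End}(F)$ and $t>0$,
Lemma~\ref{l-radius} applied to $\tau\oplus t$ gives
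$$\sup_{g\in G}|t+\tr(\tau PgP)|=\max_{\kappa\in K}|t+\tr(\tau\kappa)|.$$
Subtracting $t$ and letting $t\to\infty$, we obtain
$$\sup_{g\in G}\mathrm{Re}\,\tr(\tau PgP)
=\max_{\kappa\in K}\mathrm{Re}\,\tr(\tau\kappa).$$
Since the convex hull of $K$ is compact, (b) follows by separation. The formula for
the distance is the case $\tau=\kb\psi\phi$, because
$\|g\psi-\phi\|^2=2-2\,\mathrm{Re}\langle\phi,g\psi\rangle$.
\end{proof}

\begin{remark}
In general $K$ is larger than the dynamical group of the Galerkin approximation
$PH(u)P$, since it accounts for transitions mediated by levels outside $F$.
\end{remark}

\section{Simulation of Hamiltonians and conical intersections}\label{s-appl}

\subsection{Two copies decide which Hamiltonians can be simulated}

We have seen that states may require conservation laws of every degree. For
one-parameter groups, degree two is enough. The finite-dimensional version of this
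fact is in \cite{ZZSB}.

Fix a decomposition $\HH=\bigoplus_a\HH^a$ into irreducible subspaces. Let $Z$ be
the strongly compact group of unitary operators which are scalar on each $\HH^a$.

\begin{theorem}\label{t-two}
Assume {\bf (A)} and {\bf (B)}, and let $X$ be a self-adjoint operator having $\DD$
as a core. If $(e^{-itX})^{\otimes2}$ commutes with $\CC_2$ for all $t$, then
$e^{-itX}\in ZG$ for all $t$. If $\HH$ is irreducible, this condition is necessary
and sufficient for all the $e^{-itX}$ to belong to $G$ up to a global phase.
\end{theorem}

\begin{proof}
Necessity is clear. For sufficiency, take $F,K,P$ as in
Proposition~\ref{p-model}, and let $X_F=PXP$. Since
$(e^{-itX})^{\otimes2}\in\Al_2$, compressing to $F\otimes F$ and differentiating
gives $X_F^{(2)}\in\spn\{\kappa^{\otimes2}\}$. Taking a partial trace, we get
$X_F\in\spn K$.

Let $(Y_r)$ be a basis of the Lie algebra $\kk$ of $K$, orthonormal for the scalar
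product $-\tr(YY')$ on $\mathfrak u(F)$. The operator $\sum_rY_r\otimes Y_r$
commutes with every $\kappa^{\otimes2}$, hence with $X_F^{(2)}$. This means that
$$\sum_r\big([iX_F,Y_r]\otimes Y_r+Y_r\otimes[iX_F,Y_r]\big)=0.$$
Projecting the first factor on $\kk^\perp$ gives $[iX_F,\kk]\subset\kk$. Write
$-iX_F=Y+W$ with $Y\in\kk$ and $W\in\kk^\perp$. Then
$[W,\kk]\subset\kk\cap\kk^\perp=0$. So $W$ lies in the center of $\spn K$.

Since $F$ is invariant under $\CC_1$, it is the sum of the spaces $F\cap\HH^a$. By
irreducibility of $\HH^a$ and Proposition~\ref{p-model}(b), $\spn K$ restricts to
the full matrix algebra on each of them. Hence $W$ is scalar on each of them, and
$e^{-itX_F}=e^{tW}e^{tY}$ is, on $F$, a limit of restrictions of elements of $ZG$.

As $E\to\infty$, we have $X_F\to X$ on the core $\DD$. So $e^{-itX_F}\to e^{-itX}$
strongly \cite[Theorems VIII.21 and VIII.25]{RS}. The set $ZG$ is closed because
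$Z$ is compact, and the result follows.
\end{proof}

\subsection{The effect of a single conical intersection}

We end by illustrating the root decomposition in the setting of \cite{BGRS}. Let
$H(u)=H_0+\sum_ju_jH_j$, where $u$ ranges over an open subset of $\R^m$, $m\ge2$,
the $H_j$, $j\geq1$, are bounded, and {\bf (A)} holds. A double eigenvalue of
$H(\bar u)$ is a \emph{conical intersection} if it splits at first order along
every direction issued from $\bar u$.

The criterion of \cite{BGRS} requires such an intersection between any two
consecutive levels. This cannot happen for $-\Delta+V$ with Dirichlet conditions on
a connected domain and real control potentials, since the ground state is always
simple. One intersection is in fact enough to determine the dynamics on the
invariant subspace that it generates.

\begin{corollary}\label{c-conical}
Assume that $H(\bar u)$ has a conical intersection, with eigenspace $\Pi$, and that
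its other eigenvalues are simple. If the smallest closed invariant subspace $\HH'$
containing $\Pi$ is infinite-dimensional, then $G$ contains every unitary operator
which is the identity on $\HH'^\perp$.
\end{corollary}

\begin{proof}
Take $u_0=\bar u$ and use alternative {\bf (B1)}. By averaging, the block-diagonal
parts of $H_1$ and $H_2$ with respect to $H(\bar u)$ belong to $L^0$. By
first-order perturbation theory, the traceless parts of their blocks on $\Pi$ are
linearly independent. Their iterated brackets vanish on $\Pi^\perp$, and therefore
span $\mathfrak{sl}(\Pi)$. Choose $\hh$ containing a nonzero symmetric element of
$\mathfrak{sl}(\Pi)$. Then all weight spaces are lines, and we fix an orthonormal
basis of weight vectors.

For basis vectors, write $x\sim y$ if $x=y$ or $\kb xy\in L$. This is an
equivalence relation, and the two basis vectors $x_0,y_0$ of $\Pi$ are equivalent.
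If $x\sim y$, then $h_{xy}=\kb xx-\kb yy$ belongs to $\hh$.

Let $x\sim y$ be distinct. Suppose that a root vector $X\in L_\alpha$ maps $x$ to a
nonzero multiple of a basis vector $z\not\sim x$. Since
$[X,\kb xy]=\kb{Xx}y-\kb x{X^*y}$ and $z\not\sim y$, the vector $X^*y$ is a nonzero
multiple of a basis vector $z'\ne y$. If the class of $x$ had a third element $w$,
comparing the weights of $x$ and $z$ would give $\alpha(h_{yw})=0$, while comparing
those of $z'$ and $y$ would give $\alpha(h_{yw})\ge1$. So a class with at least
three elements spans a subspace invariant under all root vectors. By
Theorem~\ref{t-structure}(b), its closure is invariant under $G$.

Assume that the class of $x_0$ has at least three elements. Then $G$ contains the
special unitary group of the span of each finite subset of this class, and the
closed span of the class is $\HH'$. Since $\HH'$ is infinite-dimensional, the union
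of these groups is strongly dense in $\Un(\HH')$, and we are done.

Otherwise, let $\mathcal P$ be the union of the two-element classes whose weights
have the same sum as those of $x_0$ and $y_0$. This set is finite, because the
energy is bounded from below. Let $\{x,y\}\subset\mathcal P$ be a class, and let
$X,z,z'$ be as above. Then $\alpha(h_{xy})=-1$, so $X^2x\in\C y$ and
$X^{*2}y\in\C x$. Both vectors vanish, for otherwise $2\alpha$ would be the root of
$\kb yx$. In particular $z\ne z'$, and
$$[X,[X,\kb xy]]=-2\,\kb{Xx}{X^*y}$$
shows that $z\sim z'$. The class of $z$ has only two elements, since $X^*$ does not
preserve its span. The weights of $z$ and $z'$ have the same sum as those of $x$
and $y$, so $z\in\mathcal P$. Thus $\mathcal P$ spans a finite-dimensional
invariant subspace containing $\Pi$, contrary to the hypothesis.
\end{proof}

\end{document}
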